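\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title{A general parabolicity theorem for stable surfaces with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
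We prove the conjecture of Meeks and Rosenberg that a complete two-sided stable
minimal surface with boundary in $\R^3$ is $\delta$-parabolic: for every
$\delta>0$, the set of points at distance at least $\delta$ from the boundary is
parabolic. The result holds on any complete surface where $-\Delta+aK$ is
non-negative for some $a>1/4$, and this constant is optimal. We also construct a
proper branched minimal disk whose Gauss image is a hemisphere. It shows that
$\delta$ cannot be taken to be $0$. It also disproves, for immersed surfaces, a
conjecture of Meeks on stable minimal surfaces which are complete outside a set of
zero length.
\end{abstract}

\section{Introduction}

A basic question about a non-compact surface with boundary is whether its bounded
harmonic functions are determined by their boundary values. If they are, the surface
is called parabolic. A Euclidean halfplane is parabolic and a hyperbolic halfplane is
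not. For minimal and constant mean curvature (cmc) surfaces, this property is the
analytic reason behind many halfspace theorems and maximum principles at infinity.

For complete \emph{stable} minimal surfaces in $\R^3$, the conformal type is well
understood when the boundary is small. A two-sided one without boundary is a plane
\cite{dCP,FCS,Pog}. If the boundary is compact, it has finite total curvature and so
is parabolic \cite{FC}. The conformal part of these results is intrinsic. If
$-\Delta+aK$ is non-negative on a complete surface without boundary, where $K$ is the
Gauss curvature and $a>1/4$, then the surface is parabolic. This is due to S.~Kawai
\cite{Kaw} when $K\le 0$ and to P.~Castillon \cite{Cas} in general (see also
\cite{BeCa}).

When the boundary is arbitrary, parabolicity is known under extrinsic assumptions.
P.~Collin, R.~Kusner, W.~Meeks and H.~Rosenberg \cite{CKMR} proved it for proper
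minimal surfaces in a halfspace. F.~L\'opez and J.~P\'erez \cite{LoPe} proved it for
proper minimal surfaces above a negative sublinear graph whose Gauss image lies in a
hyperbolic domain; by \cite{AlLo}, the condition on the Gauss image cannot be
dropped. R.~Neel \cite{Nee} proved it for proper minimal graphs.

In connection with their maximum principle at infinity \cite{MeRo}, Meeks and
Rosenberg considered the following notion. A surface $\Sigma$ is
\emph{$\delta$-parabolic} if
$$
\Sigma(\delta)=\{p\in\Sigma\mid d(p,\partial\Sigma)\ge\delta\}
$$
is parabolic for every $\delta>0$. They conjectured that every complete stable minimal
surface with boundary in $\R^3$ is $\delta$-parabolic (see the list of problems which
ends \cite{MePe}). To our knowledge, this has remained open. Our main result is the
following (see Theorem~\ref{main} and Corollary~\ref{cmc}).

\begin{thm*}
Let $\Sigma$ be a complete Riemannian surface with non-empty boundary. If
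$-\Delta+aK$ is non-negative for some $a>1/4$, then $\Sigma$ is $\delta$-parabolic.

In particular, complete two-sided stable minimal surfaces with boundary in $\R^3$ are
$\delta$-parabolic. So are complete two-sided stable cmc $H$ surfaces with boundary in
any $3$-manifold whose scalar curvature is at least $-6H^2$.
\end{thm*}

Nothing is assumed about the topology, the size of the boundary or properness, and no
curvature bound is needed. Stability is always meant in the two-sided sense. A
one-sided surface is covered only if its two-sided double cover is stable.

A related parabolicity question arises in the halfspace theorem of L.~Mazet \cite{Maz}. He
reduces his problem to a stable surface, and keeps only the part at a definite distance
from the boundary. There, stability controls the geometry, so this part maps with
bounded distortion to a reference surface. Cut-off functions are then brought back from
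the reference surface, which has to be parabolic.

In our proof, the comparison is with the uniformizing disk. The disk is
not parabolic, and we can bound the distortion from one side only, outside a small set.
This is enough, because we use stability a second time: at infinity, the total negative
curvature of $\Sigma$ is at most $1/(4a)$ times that of the Poincar\'e metric.

Both $a>1/4$ and $\delta>0$ are necessary. On a hyperbolic halfplane, $-\Delta+aK$ is
non-negative for $a\le 1/4$ and no $\Sigma(\delta)$ is parabolic. The need for
$\delta>0$, even for proper stable surfaces in $\R^3$, comes from our second result
(see Theorem~\ref{example}).

\begin{thm*}
There is a proper branched minimal immersion of the unit disk in $\R^3$ whose Gauss map
is a diffeomorphism onto an open hemisphere.
\end{thm*}

This example has another use. A stable minimal surface immersed in $\R^3\setminus\{0\}$
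and complete outside the origin is contained in a plane \cite{CoMi2,MPR2}. Meeks
conjectured that the origin can be replaced by any closed set of zero $1$-dimensional
Hausdorff measure (see again \cite{MePe}). Our example shows that, for immersed
surfaces, this already fails for a discrete set. It does not decide the embedded case.

Section~\ref{prelim} collects what we need about stability and potential theory.
Section~\ref{secpara} gives a criterion for parabolicity in terms of the conformal
factor, and Section~\ref{secfactor} estimates this factor away from the boundary. The
main theorem is proved in Section~\ref{secmain} and the example is built in
Section~\ref{secexample}. The last section derives halfspace theorems.

\section{Preliminaries}\label{prelim}

Surfaces are smooth and connected. A surface $\Sigma$ with boundary is \emph{complete}
if it is complete as a metric space; its closed bounded subsets are then compact. We
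write $d$ for the distance to $\partial\Sigma$ and $B(p,r)$ for intrinsic balls.

\subsection{Stability}

Let $a>0$. We say that $\Sigma$ is \emph{$a$-stable} if
$$
\int_\Sigma|\nabla\phi|^2+aK\phi^2\ge0
$$
for every Lipschitz function $\phi$ with compact support in the interior of $\Sigma$.
This is equivalent to the existence of a positive solution of $\Delta u=aKu$ in the
interior \cite{FCS}. So every covering of an $a$-stable surface is $a$-stable.

A two-sided cmc $H$ surface with unit normal $n$ and second fundamental form $A$ is
\emph{stable} if $-\Delta-\Ric(n,n)-|A|^2$ is non-negative on the same test functions.
The Gauss equation gives
\begin{equation}\label{gauss}
\Ric(n,n)+|A|^2=\tfrac12(\Scal+4H^2+|A|^2)-K\ge\tfrac12(\Scal+6H^2)-K.
\end{equation}
Hence a stable cmc $H$ surface is $1$-stable if $\Scal\ge-6H^2$ along it.

\subsection{Area bounds}

The next estimate goes back to Pogorelov \cite{Pog}. For this form, see
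\cite{CoMi1,Cas} and Section~2 of \cite{MPR1}.

\begin{lem}\label{area}
Let $\Sigma$ be complete and $a$-stable with $a>1/4$. There is $C=C(a)$ such that
$\Area B(p,r)\le Cr^2$ whenever $2r<d(p)$.
\end{lem}

We recall the argument. The length $L(s)$ of $\partial B(p,s)$ satisfies
$L'\le2\pi-\int_{B(p,s)}K$ as a distribution. Use $(1-s/R)_+^b$ as a test function, with
$R=2r$ and $s$ the distance to $p$. Integrating by parts, we get
$$
\frac{2ab(2b-1)-b^2}{R^2}\int_0^R\Big(1-\frac sR\Big)^{2b-2}L(s)\,\dd s\le2\pi a.
$$
Since $4a>1$, the coefficient on the left is positive for large $b$.

\subsection{Potential theory in the disk}\label{potential}

On the unit disk $\D$, the symbols $\nabla$, $\Delta$ and all integrals refer to the
Euclidean metric. We put
$$
y=1-|z|^2,\qquad t=-\log y,\qquad\text{so that}\quad\Delta t=4/y^2.
$$
For $x\in\D$, let $D_r(x)$ be the closed ball of radius $r$ about $x$ for the distance
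$|z-x|/|1-\bar xz|$. It is the image of $D_r=\{|z|\le r\}$ by an automorphism of $\D$
sending $0$ to $x$. For fixed $r$, its area is comparable to $y(x)^2$, and $y$ is
comparable to $y(x)$ on it.

The \emph{capacity} $\capa E$ of a compact set $E\subset\D$ is the infimum of
$\int|\nabla\phi|^2$ over the Lipschitz functions with compact support in $\D$ such that
$\phi\ge1$ on $E$. We use three classical facts (see \cite{Ran}).

\begin{enumerate}
\item[(P1)] If $E$ has smooth boundary, its capacitary potential $P_E\ge0$ is continuous
and superharmonic, equal to $1$ on $E$ and harmonic outside $E$. Moreover
$2\pi P_E(0)=\int\log(1/|\zeta|)\,\dd\mu(\zeta)$ for a measure $\mu$ on $E$ of mass
$\capa E$.
\item[(P2)] A segment of length $\ell$ has capacity at least $2\pi/\log(8/\ell)$.
\item[(P3)] (Beurling's projection theorem.) There is $b_0\in(0,1)$ with the following
property. If $v\le1$ is continuous and subharmonic in $\D$, and vanishes at some point
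of each circle $\{|z|=r\}$ with $1/2\le r<1$, then $v(0)\le1-b_0$.
\end{enumerate}

\section{Parabolic subsets}\label{secpara}

The first term in the next definition is taken from \cite{Gri}.

\begin{defn}
A subset $E$ of the interior of $\Sigma$ is \emph{massive} if there is a continuous
subharmonic function $v$ on the interior of $\Sigma$, with $0\le v\le1$, which vanishes
outside $E$ and is not identically zero. A closed set $E$ with non-empty frontier is
\emph{parabolic} if it is not massive.
\end{defn}

Thus $E$ is parabolic exactly when every bounded continuous function on $E$, which is
subharmonic in the interior of $E$ and non-positive on its frontier, is non-positive.
Indeed, the positive part of such a function extends by $0$ to a subharmonic function.
In particular, bounded harmonic functions on a parabolic set are determined by their
boundary values.

Now let $g=e^{2\sigma}|\dd z|^2$ be a smooth metric on $\D$. Since
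$K\,\dd A_g=-\Delta\sigma\,\dd x$, it is $a$-stable if and only if
\begin{equation}\label{stab}
a\int\phi^2\Delta\sigma\le\int|\nabla\phi|^2
\end{equation}
for every Lipschitz $\phi$ with compact support. We set
$$
\rho=\sigma-t,\qquad\text{so that}\quad g=e^{2\rho}\frac{|\dd z|^2}{(1-|z|^2)^2}.
$$
The function $\rho$ compares $g$ with the Poincar\'e metric. It is unchanged when we
change the coordinate by an automorphism of $\D$, while $t$ changes by a bounded amount.

\begin{prop}\label{criterion}
Let $g$ be $a$-stable with $a>1/4$, and let $0\le\theta<1-\frac1{4a}$. Then, for every
constant $C_0$, the set $E=\{\rho+\theta t+C_0>0\}$ is not massive.
\end{prop}

The test function in the proof is essentially the square root of a Green function.
Test functions of this kind are well known; see for instance \cite{MSW}.

\begin{proof}
Put $\gamma=1-\theta$, so that $a\gamma>1/4$. Fix $\eps\in(0,1/2)$ such that
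\begin{equation}\label{choice}
a\gamma(1-\eps)(1-2\eps)>1/4.
\end{equation}
Suppose that $E$ is massive, and let $v$ be as in the definition, with $\sup v=1$. After
an automorphism of $\D$ and an increase of $C_0$, we can assume $v(0)>1-\eps$. The
function
$$
h=\sigma-\gamma t+C_0
$$
is positive on $E$. Let $s\in(0,1/2)$ and $r=1-s$. Below, $O(1)$ denotes quantities
which stay bounded as $s\to0$.

The compact set $\{v\ge\eps\}\cap D_r$ lies in the open set $E$. Choose a smooth open
set, relatively compact in $E$, which contains it, and let $U$ be the component
containing $0$. Let $\omega$ be the harmonic measure of $U$ at $0$. Since $v<\eps$ on
$\partial U\cap D_r$, we have $v(0)\le\eps+\omega(\{|\zeta|>r\})$. So
$$
\omega(\{|\zeta|>r\})\ge1-2\eps.
$$
The Green function of $U$ with pole at $0$, extended by zero, is
$$
G(z)=-\log|z|+\int\log|z-\zeta|\,\dd\omega(\zeta),
$$
and it satisfies $G\le-\log|z|$. Taking the mean over the circle of radius $u\le r$, we
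obtain
\begin{equation}\label{mean}
\frac1{2\pi}\int_0^{2\pi}G(ue^{i\alpha})\,\dd\alpha
=\int\log^+\frac{|\zeta|}u\,\dd\omega(\zeta)\ge(1-2\eps)\log\frac ru.
\end{equation}

We apply \eqref{stab} to
$$
\phi=\big(\sqrt{\min(G,1)}-\sqrt s\big)_+,
$$
which is Lipschitz with compact support in $U$. The flux of $G$ through its regular
level sets is $2\pi$, so the coarea formula gives
\begin{equation}\label{energy}
\int|\nabla\phi|^2=\int_{\{s<G<1\}}\frac{|\nabla G|^2}{4G}=\frac\pi2\log\frac1s.
\end{equation}
Since $\Delta\sigma=\Delta h+\gamma\Delta t$, there are two terms to estimate on the left
of \eqref{stab}.

For the first one, Taylor's formula gives
$$
\phi^2=\int_s^1k(\tau)\big((G-\tau)_+-(G-1)_+\big)\,\dd\tau,\qquad
k(\tau)=\frac{\sqrt s}{2\tau^{3/2}},
$$
and $\int_s^1k\le1$. For $\tau>0$, we have
$\Delta(G-\tau)_+=2\pi(\omega_\tau-\delta_0)$, where $\omega_\tau$ is a probability
measure on $\{G=\tau\}$. Now $h>0$ on $U$, and $\{G=1\}\subset D_{1/e}$. Hence
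\begin{equation}\label{first}
\int\phi^2\Delta h=2\pi\int_s^1k(\tau)\Big(\int h\,\dd\omega_\tau-\int h\,\dd\omega_1\Big)
\dd\tau\ge-2\pi\max_{D_{1/e}}|h|.
\end{equation}

For the second one, we work on the annulus $\{1/e\le|z|\le r\}$, where $G\le1$. There,
$2\sqrt{sG}\le\eps G+s/\eps$ implies $\phi^2\ge(1-\eps)G-s/\eps$. Since $\Delta t>0$,
inequality \eqref{mean} yields
\begin{align}
\int\phi^2\Delta t
&\ge2\pi\int_{1/e}^r\Big((1-\eps)(1-2\eps)\log\frac ru-\frac s\eps\Big)
\frac{4u\,\dd u}{(1-u^2)^2}\notag\\
&=2\pi(1-\eps)(1-2\eps)\log\frac1s+O(1).\label{second}
\end{align}

We insert \eqref{energy}, \eqref{first} and \eqref{second} in \eqref{stab}, divide by
$2\pi\log(1/s)$ and let $s\to0$. This gives $a\gamma(1-\eps)(1-2\eps)\le1/4$, which
contradicts \eqref{choice}.
\end{proof}

\section{The conformal factor away from the boundary}\label{secfactor}

In this section, $\Sigma$ is complete and $a$-stable with $a>1/4$, and its interior is
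$(\D,e^{2\sigma}|\dd z|^2)$. To use Proposition~\ref{criterion}, we would like $\rho$ to
be bounded from below on $\Sigma(\delta)$. We prove an integral substitute for this
bound. The first step concerns lengths.

\begin{lem}\label{segment}
There are $c>0$ and $m\ge1$, depending only on $a$, with the following property. If
$I\subset D_{1/2}\cap\Sigma(\delta)$ is a Euclidean segment of Euclidean length $\ell$,
then its length for $g$ is at least $c\,\delta\ell^m$.
\end{lem}

\begin{proof}
Let $\lambda$ be the length of $I$ for $g$ and let $p\in I$. Since $\ell\le1$, we can
assume $\lambda<\delta/8$. Let $n\ge1$ be the integer such that
$2^n\lambda\le\delta/4<2^{n+1}\lambda$. For $0\le j<n$, let $\chi_j$ be equal to $1$ on
$B(p,2^j\lambda)$, equal to $0$ outside $B(p,2^{j+1}\lambda)$, and affine in the distance
to $p$ in between. By Lemma~\ref{area}, the Dirichlet integral of $\chi_j$ is at most
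$C(a)$.

The gradients of the $\chi_j$ are carried by disjoint annuli. So the Dirichlet integral
of $\frac1n\sum_j\chi_j$ is at most $C(a)/n$. This function equals $1$ on $I$ and has
compact support in $\D$. The Dirichlet integral is conformally invariant, so (P2) gives
$n\le C(a)\log(8/\ell)$. Since $\lambda>2^{-n-3}\delta$, the lemma follows.
\end{proof}

The next proof starts by testing stability with a negative power of the conformal factor,
as in \cite{dCP,FCS}.

\begin{lem}\label{local}
There is $C_1=C_1(a,\delta)$ with the following property. If
$D_{1/2}(x)\subset\Sigma(\delta)$, there is a Lipschitz function $\psi$ with compact
support in $\D$ such that
$$
\psi=e^{-a\rho}\ \text{ on }D_{1/5}(x),\qquad\int|\nabla\psi|^2\le C_1.
$$
\end{lem}

\begin{proof}
The statement is invariant under automorphisms of $\D$, so we assume $x=0$. Constants
$C$ depend only on $a$ and $\delta$.

Put $F=e^{-a\sigma}$. Let $\chi$ be Lipschitz with compact support and let $\phi=F\chi$.
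We have $-a\phi\nabla\sigma=\chi\nabla F=\nabla\phi-F\nabla\chi$. So \eqref{stab} reads
$$
2\int\nabla\phi\cdot(\nabla\phi-F\nabla\chi)\le\int|\nabla\phi|^2.
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{cacc}
\int|\nabla(F\chi)|^2\le4\int F^2|\nabla\chi|^2.
\end{equation}

Let $J(r)=\int_{D_r}F^2$. Take $1/3\le r<r'\le1/2$, and set $\bar r=(r+r')/2$ and
$\ell=(r'-r)/8$. A radial cut-off in \eqref{cacc} gives
\begin{equation}\label{cacc2}
\int_{D_{\bar r}}|\nabla F|^2\le\frac{16}{(r'-r)^2}J(r').
\end{equation}
Cover $D_r$ by those squares of a grid of side $\ell$ which meet it. They all lie in
$D_{\bar r}$. Let $I$ be a horizontal segment of length $\ell$ in one of them. By
Lemma~\ref{segment}, $\max_Ie^\sigma\ge c\,\delta\ell^m$, so $\min_IF\le C\ell^{-am}$.
Therefore
$$
\int_IF^2\le2\ell\big(\min_IF\big)^2+2\ell^2\int_I|\nabla F|^2
\le C\ell^{1-2am}+2\ell^2\int_I|\nabla F|^2.
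$$
We integrate in the vertical direction, sum over the squares and use \eqref{cacc2}. This
gives
$$
J(r)\le C(r'-r)^{-2am}+\tfrac12J(r').
$$
Choose $q\in(0,1)$ with $2q^{2am}>1$, and apply this inequality to the radii
$r_i=\frac12-\frac{q^i}6$, $i\ge0$. Since $J(1/2)$ is finite, we get
$$
J(1/3)\le C\sum_{i\ge0}(2q^{2am})^{-i}\le C.
$$

Finally, fix a smooth $\chi$ supported in $D_{1/3}$ and equal to $y^{-a}$ on $D_{1/5}$.
Then $\psi=F\chi$ equals $e^{-a\rho}$ on $D_{1/5}$, and \eqref{cacc} bounds its
Dirichlet integral.
\end{proof}

\section{The parabolicity theorem}\label{secmain}

\begin{thm}\label{main}
Let $\Sigma$ be a complete Riemannian surface with non-empty boundary. If $\Sigma$ is
$a$-stable for some $a>1/4$, then $\Sigma(\delta)$ is parabolic for every $\delta>0$.
\end{thm}

\begin{proof}
Suppose that $\Sigma(\delta)$ is massive, and let $v$ be as in the definition, with
$\sup v=1$. The universal cover of $\Sigma$ is complete and $a$-stable. Its distance to
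the boundary is the lift of $d$, and $v$ lifts too. So we can assume that $\Sigma$ is
simply connected.

The function $v$ is not constant, since it vanishes near $\partial\Sigma$. Hence the
interior of $\Sigma$ is not conformally $\C$. We identify it with $\D$ and use the
notation of the preceding sections. We shrink $\Sigma(\delta)$ twice, keeping it massive,
until Proposition~\ref{criterion} applies.

\begin{claim}\label{claim1}
The set $X=\{x\in\D\mid D_{1/2}(x)\subset\Sigma(\delta)\}$ is massive.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim1}]
Let $x\notin X$, and choose the coordinate so that $x=0$. There is $p\in D_{1/2}$ with
$d(p)<\delta$. A shortest path from $p$ to $\partial\Sigma$ stays in $\{d<\delta\}$, so
$v$ vanishes along it. It leaves every compact subset of $\D$, so it meets each circle
$\{|z|=r\}$ with $1/2\le r<1$. By (P3), $v(x)\le1-b_0$.

Hence $v_1=(v-1+b_0)_+$ vanishes outside $X$. It is continuous and subharmonic, and it
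is not identically zero because $\sup v=1$.
\end{proof}

Fix $\theta$ with $0<\theta<1-\frac1{4a}$.

\begin{claim}\label{claim2}
For some constant $C_0$, the set $\{\rho+\theta t+C_0>0\}$ is massive.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim2}]
Let $(x_j)$ be a maximal family of points of $X$ such that $x_i\notin D_{1/5}(x_j)$ for
$i\ne j$, and put $y_j=y(x_j)$. The disks $D_{1/5}(x_j)$ cover $X$. The disks
$D_{1/20}(x_j)$ are disjoint, so the family is locally finite in $\D$ and
\begin{equation}\label{sum}
\sum_jy_j^{1+2a\theta}\le C\int_\D y^{2a\theta-1}<+\infty.
\end{equation}

Let $\psi_j$ be the function given by Lemma~\ref{local} at $x_j$, and consider the compact
set
$$
E_j=\{z\in D_{1/5}(x_j)\mid e^{-a\rho(z)}\ge y_j^{-a\theta}\}.
$$
If $E_j$ is empty, put $P_j=0$. Otherwise, choose a smooth compact neighborhood
$\widehat E_j\subset D_{1/3}(x_j)$ of $E_j$ on which $\psi_j\ge\frac12y_j^{-a\theta}$, and
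let $P_j$ be its capacitary potential. The test function $2y_j^{a\theta}\psi_j$ shows that
$$
\capa\widehat E_j\le4C_1y_j^{2a\theta}.
$$
For all but finitely many $j$, we have $\log(1/|\zeta|)\le Cy_j$ on $D_{1/3}(x_j)$. Then
(P1) gives $P_j(0)\le Cy_j^{1+2a\theta}$. By \eqref{sum}, $\sum_jP_j(0)$ is finite.

On any disk $D_r$, all but finitely many $P_j$ are harmonic. By Harnack's inequality, the
series $\sum_jP_j$ converges locally uniformly. Let $x_*$ be a point where $v_1>0$, and
choose $N$ such that $P=\sum_{j\ge N}P_j$ satisfies $P(x_*)<v_1(x_*)$. Then
$$
v_2=(v_1-P)_+
$$
is continuous, subharmonic, at most $1$ and not identically zero. It vanishes outside $X$
and on every $E_j$ with $j\ge N$.

Let $z$ be a point where $v_2(z)>0$. It belongs to some $D_{1/5}(x_j)$. If $j\ge N$, then
$z\notin E_j$, so $\rho(z)>-\theta t(x_j)\ge-\theta t(z)-C$. If $j<N$, then $z$ lies in a
fixed compact set, on which $\rho+\theta t$ is bounded. So $v_2$ vanishes outside
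$\{\rho+\theta t+C_0>0\}$ if $C_0$ is large.
\end{proof}

Claim~\ref{claim2} contradicts Proposition~\ref{criterion}, and the theorem is proved.
\end{proof}

Together with \eqref{gauss}, this gives the conjecture of Meeks and Rosenberg, which is
the case $M=\R^3$, $H=0$ of the next statement.

\begin{cor}\label{cmc}
Let $\Sigma$ be a complete two-sided stable cmc $H$ surface with non-empty boundary,
immersed in a Riemannian $3$-manifold $M$. If $\Scal\ge-6H^2$ along $\Sigma$, then
$\Sigma$ is $\delta$-parabolic.
\end{cor}

\section{A proper stable branched disk}\label{secexample}

In this section we show that $\delta>0$ is needed in Corollary~\ref{cmc}, and we disprove
Meeks' conjecture for immersed surfaces. The construction controls the distance to the
origin through the support function, which also plays a role in \cite{LoPe}. It uses a
lacunary series; this is a classical way to make holomorphic data large along the whole
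boundary of the disk (compare \cite{RaUl}).

Let $\Phi$ be holomorphic on $\D$. The Weierstrass formulas without integrals define a
map $Y=\re Z:\D\to\R^3$, where
$$
Z=\Phi''V+2\Phi'\,(z,-iz,-1)+2\Phi\,(-1,i,0),\qquad V=\big(1-z^2,\,i(1+z^2),\,2z\big).
$$
We have $Z'=\Phi'''V$ and $V\cdot V=0$. So, if $\Phi'''\not\equiv0$, the map $Y$ is a
conformal minimal immersion with branch points at the zeros of $\Phi'''$. Its Gauss map is
$$
n=\frac{(2\re z,\,2\im z,\,|z|^2-1)}{1+|z|^2},
$$
a diffeomorphism onto the open lower hemisphere. A direct computation gives
$$
|\re(\Phi''V)|=(1+|z|^2)|\Phi''|,\qquad
\langle Y,n\rangle=\re\Big(2\Phi'-\frac{4\bar z\,\Phi}{1+|z|^2}\Big).
$$
Thus there is an absolute constant $C$ such that
\begin{equation}\label{lower}
|Y|\ge|\Phi''|-C(|\Phi'|+|\Phi|)\qquad\text{and}\qquad|Y|\ge2|\re\Phi'|-2|\Phi|.
\end{equation}

\begin{thm}\label{example}
Let $\Lambda$ be a large enough constant, and define $\Phi$ by $\Phi(0)=0$ and
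$$
\Phi'(z)=\sum_{j\ge0}(-\Lambda)^jz^{3^j}.
$$
Then $Y:\D\to\R^3$ is proper. Moreover:
\begin{enumerate}
\item There is a closed discrete set $\mathcal A\subset\R^3$ such that the restriction of
$Y$ to $\D\setminus Y^{-1}(\mathcal A)$ is a connected, two-sided, non-flat, stable
minimal immersion in $\R^3\setminus\mathcal A$ which is complete outside $\mathcal A$.
\item There is a properly immersed two-sided stable minimal surface with boundary in
$\R^3$ which is not parabolic.
\end{enumerate}
\end{thm}

\begin{proof}
The series converges on $\D$. Write $T_j=(-\Lambda)^jz^{3^j}$ and
$\xi_j=|T_{j+1}/T_j|=\Lambda|z|^{2\cdot3^j}$. The sequence $(\xi_j)$ decreases to $0$ and
$\xi_{j+1}=\xi_j^3/\Lambda^2$. So, for $|z|$ close to $1$, there is a unique $k$ with
$\Lambda^{-1/2}<\xi_k\le\Lambda^{1/2}$, and $k\to\infty$ as $|z|\to1$. Put
$$
w=\Lambda z^{2\cdot3^k}=-T_{k+1}/T_k,\qquad\mu=\max(|T_k|,|T_{k+1}|).
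$$
Then $\mu\ge|T_k|\ge\Lambda^{k-3/4}$, which tends to infinity as $|z|\to1$. For $j\ge1$,
both $|T_{k-j}|$ (if $j\le k$) and $|T_{k+1+j}|$ are at most $\Lambda^{-j/2}\mu$. So, for
$\Lambda\ge36$ and with absolute implied constants,
\begin{align*}
\Phi'&=T_k(1-w)+O(\Lambda^{-1/2}\mu),\\
z\Phi''&=3^k\big(T_k(1-3w)+O(\Lambda^{-1/2}\mu)\big),\\
\Phi&=O(3^{-k}\mu).
\end{align*}

Suppose first that $|1-3w|\ge1/2$. Considering $|w|\le1$ and $|w|>1$ separately, we see
that $|T_k(1-3w)|\ge\mu/2$. For large $\Lambda$, this gives $|\Phi''|\ge3^k\mu/4$. By the
first inequality in \eqref{lower}, $|Y|\ge\mu$ when $k$ is large.

Suppose now that $|1-3w|<1/2$. Then $|w|<1/2$, so $\mu=|T_k|$. Moreover
$|\arg w|<\pi/6$, so $T_k=(-\Lambda)^kz^{3^k}$ makes an angle less than $\pi/12$ with the
real axis. Writing $1-w=\frac23+\frac13(1-3w)$, we get
$$
|\re(T_k(1-w))|\ge\Big(\frac23\cos\frac\pi{12}-\frac16\Big)\mu>\frac25\,\mu.
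$$
For large $\Lambda$, this gives $|\re\Phi'|\ge\mu/3$. By the second inequality in
\eqref{lower}, $|Y|\ge\mu/2$ when $k$ is large.

In both cases $|Y|\ge\mu/2$, so $Y$ is proper. Away from the branch points, the surface
is stable, because $-n_3$ is a positive Jacobi function. It is not flat, because $n$ is
not constant.

Let $\mathcal A$ be the image of the set of branch points. This set is locally finite in
$\D$ and $Y$ is proper, so $\mathcal A$ is closed and discrete. The fibers of $Y$ are
finite, so $Y^{-1}(\mathcal A)$ is locally finite and its complement is connected. A
divergent path of finite length in this complement has bounded image, so it stays in a
compact subset of $\D$. Hence its image converges to a point of $\mathcal A$. This is the
meaning of completeness outside $\mathcal A$, and Assertion 1 is proved.

For Assertion 2, choose a locally finite family of disjoint closed disks centered at the
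branch points. Take them so small that the sum $P$ of their capacitary potentials is less
than $1$ at some point. Let $\Sigma$ be the complement in $\D$ of their interiors. It is
properly immersed by $Y$, and stable. The function $(1-P)_+$ is bounded and subharmonic,
vanishes on $\partial\Sigma$ and is not identically zero. So $\Sigma$ is not parabolic.
\end{proof}

\section{Halfspace theorems in some ambient spaces}

Although the whole surface may fail to be parabolic, Theorem~\ref{main} gives a maximum
principle at infinity for geometric functions on it.

\begin{prop}\label{maxinf}
Let $\Sigma$ be as in Theorem~\ref{main}. Let $f$ be a uniformly continuous function on
$\Sigma$ which is bounded from below and superharmonic in the interior. Then
$\inf_\Sigma f=\inf_{\partial\Sigma}f$.
\end{prop}

\begin{proof}
Let $m=\inf_{\partial\Sigma}f$ and $\eps>0$. For small $\delta$, we have $f\ge m-\eps$ on
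$\{d\le\delta\}$. So $(m-\eps-f)_+$ is bounded and subharmonic, and vanishes outside
$\Sigma(\delta)$. By Theorem~\ref{main}, it is identically zero.
\end{proof}

\begin{example}
Let $\Sigma$ be a complete two-sided stable minimal surface with non-empty boundary in
$\R^3$, not necessarily proper. If $x_3$ is bounded from below on $\Sigma$, then $\Sigma$
lies in every halfspace $\{x_3\ge c\}$ which contains $\partial\Sigma$.
\end{example}

\begin{example}
Consider the upper halfspace model of $\H^3$ and the Busemann function $f=\log x_3$, whose
Hessian is $\dd f^2-g_{\H^3}$. On a cmc $1$ surface, with $n$ the direction of the mean
curvature vector,
$$
\Delta f=-\big(1-\langle n,\nabla f\rangle\big)^2\le0.
$$
Here $\Scal=-6H^2$, so Proposition~\ref{maxinf} applies. If a complete stable cmc $1$
surface with non-empty boundary lies in a horoball, then it lies in every concentric
horoball which contains its boundary.
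\end{example}

We end by coming back to the theorem of \cite{Maz}. Let $\Sigma_0$ be an orientable
surface, and let $M=\Sigma_0\times[0,\eps]$ carry a complete metric
$\dd\sigma_s^2+\dd s^2$. Assume that $M$ is \emph{regular} in the sense of \cite{Maz}: it
has bounded geometry, and the slices $\{s=\text{const}\}$ have uniformly bounded second
fundamental form and project uniformly quasi-isometrically onto $\Sigma_0$. Let $S$ be a
properly immersed cmc $H_0$ surface in $\{s>0\}$, closed in $M$, whose boundary (possibly
empty) lies in $\{s=\eps\}$. Assume one of the following conditions.
\begin{enumerate}
\item The slices have mean curvature at most $H_0$ with respect to $-\partial_s$, and the
mean curvature vector of $S$ points into the component of $M\setminus S$ which contains
$\{s=0\}$.
\item The slices have mean curvature at least $H_0$ with respect to $\partial_s$.
\end{enumerate}
Mazet proves that $S$ lies in a slice if $\Sigma_0$ is parabolic. We can trade this
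hypothesis for a curvature condition.

\begin{prop}
In this situation, suppose that $\Scal\ge-6H_0^2$ on $M$. Then $S$ lies in a slice,
whatever the conformal type of $\Sigma_0$.
\end{prop}

\begin{proof}
Suppose that $s$ is not constant on $S$. Sections 5 and 6.2 of \cite{Maz} produce the
following objects without using the parabolicity of $\Sigma_0$:
\begin{itemize}
\item numbers $\eps_1<\eps'$ and a complete two-sided stable cmc $H_0$ surface $S'$ with
$\partial S'\subset\{s=\eps'\}$;
\item a component $S''$ of $S'\cap\{s\le\eps_1\}$ on which $s$ is not constant;
\item a constant $\kappa>0$ such that $e^{-\kappa s}$ is subharmonic on $S''$.
\end{itemize}
Extend the function $e^{-\kappa s}-e^{-\kappa\eps_1}$ on $S''$ by zero to the component
$\Sigma$ of $S'$ containing $S''$. We obtain a bounded, non-negative, non-constant
subharmonic function.

If $\partial\Sigma\ne\emptyset$, this function vanishes outside $\Sigma(\eps'-\eps_1)$,
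which contradicts Corollary~\ref{cmc}. If $\partial\Sigma=\emptyset$, then $\Sigma$ is
complete and $1$-stable, so it is compact or parabolic by \cite{FCS}. This is again a
contradiction.
\end{proof}

\end{document}
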